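\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem,hyperref}
\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sha}{\mathord}{mcy}{"58}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\wM}{\widehat{M}}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Li}{Li}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
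\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title[Eisenstein congruences and Tate--Shafarevich groups]{Eisenstein congruences at composite level and the distribution of Tate--Shafarevich groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Mazur's 1977 descent showed that a newform of prime level that is congruent to an Eisenstein series has Mordell--Weil rank zero and trivial Tate--Shafarevich group at the Eisenstein prime. At composite level both conclusions can fail. We study the levels obtained from a prime $\ell_0\equiv1\pmod p$ by adding $k$ primes that are not $\pm1$ modulo $p$. We show that one alternating matrix, built from triple Massey products, governs the Selmer groups of all the Eisenstein newforms of such a level, and that this matrix is equidistributed. For every even $k$, Mazur's theorems follow for an explicit proportion of levels, always more than $99\%$. As $\ell_0$ tends to $1$ $p$-adically, we determine the distribution of the entire $p$-primary Tate--Shafarevich group of the newform closest to the Eisenstein series. This newform has rank zero, yet for large $k$ its Tate--Shafarevich group follows Delaunay's law for rank one.
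\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An Eisenstein congruence carries information in two directions. Ribet \cite{Rib} used the cusp form to construct class fields, while Mazur \cite{Maz} used class field theory to carry out a descent on the abelian variety of the cusp form. The first direction has since been refined into a dictionary between the number of congruences, Massey products, and class groups, first at prime level \cite{CE,WWE1} and then at squarefree level \cite{WWE2,HWWE,HPWW}. In this paper we apply the same Massey products in the second direction. They give an exact descent at composite level, and we determine how the outcome of this descent is distributed.

\subsection{Mazur's Eisenstein quotient}
Let $p\ge5$ and $\ell_0\equiv1\pmod p$ be primes. Fix an embedding $\overline\Q\subset\overline\Q_p$, let $v$ be the valuation with $v(p)=1$, and put
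\[
s=v(\ell_0-1),\qquad \Lambda=\Z/p^s\Z .
\]
The \emph{depth} of a newform $f$ of weight $2$ and level $\Gamma_0(N)$ is
\[
d(f)=\min_{q\nmid Np}v(a_q(f)-q-1),
\]
where $q$ runs over primes. We call $f$ \emph{Eisenstein} if $d(f)>0$. If there are Eisenstein newforms of level $N$, let $\bT$ be the $\Z_p$-algebra generated by the operators $T_q$, for $q\nmid Np$, acting on them. Let $I\subset\bT$ be the ideal generated by the elements $T_q-q-1$.

For an Eisenstein newform $f$, let $\fp$ be the prime of its coefficient field given by our embedding, and let $\cO$ be the completed ring of integers. By Ribet's lemma, the isogeny class attached to $f$ contains an abelian variety $A_f$, with an action of the maximal order, for which $A_f[\fp]$ is a non-split extension containing a rational point of order $p$. This determines $A_f[\fp^\infty]$. We write $\Sel(f)$ and $\Sha(f)$ for the $\fp^\infty$-Selmer group and the $\fp$-primary Tate--Shafarevich group of $A_f$ over $\Q$.

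For $N=\ell_0$, Mazur \cite{Maz} proved that $I$ is principal and that every Eisenstein newform satisfies
\begin{equation}\label{eq:mazur}
A_f(\Q)\text{ is finite}\qquad\text{and}\qquad\Sha(f)=0 .
\end{equation}
Together, the two conditions say that $\Sel(f)=0$. Our goal is to find out what replaces \eqref{eq:mazur} when primes are added to the level.

\subsection{Adding many primes}
Call a prime $\ell$ \emph{admissible} if $\ell\not\equiv0,\pm1\pmod p$. Let $\cN_k$ be the set of levels $N=\ell_0\ell_1\cdots\ell_k$ with $\ell_1<\dots<\ell_k$ admissible. An Eisenstein newform of such a level has root number $(-1)^k$.

The case in which $k=1$ and $\ell_1$ is a $p$th power modulo $\ell_0$ is the subject of \cite{HWWE,HPWW}. There a certain triple Massey product measures the splitting of $\ell_1$ in a class field of a metabelian number field, and Hsu, Pozzi, Wake, and Wang-Erickson deduce its vanishing from conjectural properties of Hecke algebras in tame families. We will see that this product is a diagonal entry of an alternating matrix. In \S\ref{sec:symbol} we define a discrete logarithm $\lambda(\ell)\in\Lambda$ and an alternating symbol $[\ell,\ell']\in\Lambda$, and we attach to $N\in\cN_k$ the matrix
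\begin{equation}\label{eq:matrix}
M_N=\begin{pmatrix}0&-\lambda(\ell_j)\\ \lambda(\ell_i)&[\ell_i,\ell_j]\end{pmatrix}_{1\le i,j\le k}
\end{equation}
of size $k+1$. Let $\nu(N)$ be the dimension of the kernel of $M_N$ modulo $p$.

\begin{thm}\label{thm:descent}
Let $f$ be an Eisenstein newform of level $N\in\cN_k$. Then $d(f)\le s$, and for every ideal $\fa$ with $I\cO\subset\fa\subsetneq\cO$ there is an isomorphism
\[
\cO/\fa\ \oplus\ \Sel(f)[\fa]\ \cong\ \ker\big(M_N\mid(\cO/\fa)^{k+1}\big).
\]
Moreover, $I$ can be generated by $\nu(N)$ elements.
\end{thm}

In particular, $\Sel(f)[\fp]$ has dimension $\nu(N)-1$ for every Eisenstein newform of level $N$. If there are so many Eisenstein congruences that $I$ is not principal, then \eqref{eq:mazur} fails for all of these newforms at once.

\subsection{How often Mazur's theorems persist}
Fix $p$, $\ell_0$, and $k\ge1$. Density means natural density within $\cN_k$, ordered by size.

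\begin{thm}\label{thm:density}
The matrix $M_N$ is equidistributed among the alternating matrices of size $k+1$ over $\Lambda$. This has the following consequences.
\begin{enumerate}[label=(\roman*)]
\item Let $k$ be even. Every $N\in\cN_k$ carries an Eisenstein newform. The levels at which all Eisenstein newforms satisfy \eqref{eq:mazur} have density exactly
\[
\prod_{i=1}^{k/2}\big(1-p^{-2i-1}\big)>0.99 .
\]
At each such level $I$ is principal. If also $N$ is odd and $\ell_0\equiv1\pmod4$, then $L(f,1)\neq0$ for every Eisenstein newform $f$ of that level.
\item Let $k$ be odd. Outside a set of levels of density less than $2p^{-6}$, every Eisenstein newform has $\Sel(f)\cong\cO\otimes\Q_p/\Z_p$. There is no Eisenstein newform unless $\Pf(M_N)\equiv0\pmod p$.
\end{enumerate}
\end{thm}

\subsection{Deep congruences and Tate--Shafarevich groups}
Theorem \ref{thm:descent} sees $\Sel(f)$ only up to the depth of $f$. To see the whole group, we show that almost every level carries a very deep congruence when $s$ is large.

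For even $k$ and a finite abelian $p$-group $G$, let $P_k(G)$ be the probability that the cokernel of a Haar-random alternating matrix of size $k+1$ over $\Z_p$ has torsion subgroup isomorphic to $G$.

\begin{thm}\label{thm:main}
Let $k\ge2$ be even, and put $n=k/2+1$ and $\varepsilon=np^{-s/(4n)}$. There is a subset $\cN_k'\subset\cN_k$ of density at least $1-\varepsilon$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item Each $N\in\cN_k'$ carries exactly one newform $f_N$ of depth greater than $s/2$. It has $\cO=\Z_p$, and both $A_{f_N}(\Q)$ and $\Sha(f_N)$ are finite.
\item For every $G$, the set of $N\in\cN_k'$ with $\Sha(f_N)\cong G$ has a density in $\cN_k$, and this density lies between $P_k(G)-\varepsilon$ and $P_k(G)$.
\end{enumerate}
\end{thm}

The error $\varepsilon$ tends to $0$ as $\ell_0$ tends to $1$ in $\Z_p$. If $G$ has a non-degenerate alternating pairing, with automorphism group $\mathrm{Sp}(G)$, then \cite[Thms.\ 1.6 and 1.10]{BKLPR} give
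\[
\lim_{k\to\infty}P_k(G)=\frac1{\#\mathrm{Sp}(G)}\prod_{i\ge2}\big(1-p^{1-2i}\big).
\]
This is the law that Delaunay \cite{Del} predicts for elliptic curves of rank \emph{one}, although $A_{f_N}$ has rank zero. The reason is visible in Theorem \ref{thm:descent}: the kernel that an alternating matrix of odd size must have is occupied by a rational torsion point of large order.

\begin{cor}\label{cor:all}
Let $H\neq0$ be a finite abelian $p$-group, minimally generated by $r$ elements. There are infinitely many Eisenstein newforms $f$, of squarefree level with exactly $2r+1$ prime factors, such that $\cO=\Z_p$, $A_f(\Q)$ is finite, and $\Sha(f)\cong H\times H$.
\end{cor}

Thus $\#\Sha(f)$ is already unbounded, for fixed $p$, at levels with three prime factors. Theorem \ref{thm:descent} shows that $2r+1$ is the least possible number of primes in our family.

\subsection{Examples}
\begin{eg}
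Let $k=1$. Then $\nu(N)=2$ if $\ell_1$ is a $p$th power modulo $\ell_0$, and $\nu(N)=0$ otherwise. So each of the newforms in \cite{HPWW}, such as those of levels $11\cdot23$ and $11\cdot67$ for $p=5$, has Selmer corank one.
\end{eg}

\begin{eg}
Let $k=2$. Then \eqref{eq:mazur} fails if and only if $\lambda(\ell_1)$, $\lambda(\ell_2)$, and $[\ell_1,\ell_2]$ all vanish modulo $p$. For $p=5$ it therefore holds at level $11\ell_1\ell_2$ whenever $\ell_1\not\equiv\pm1\pmod{11}$, for instance at level $66$.
\end{eg}

\subsection{Earlier work, and what remains open}
Several ingredients have close antecedents. The class $c$ of \S\ref{sec:symbol} comes from \cite{CE,WWE1}. The use of the mass formula to produce Eisenstein newforms, and of CM points to show that at least one of them has $L(f,1)\ne0$, follows Martin \cite{Mar}; see also the results of Ribet and Yoo \cite{Yoo}. Fisher \cite{Fis} studied the Cassels--Tate pairing for elliptic curves with a rational point of order $5$, and Dummigan \cite{Dum} used a rational torsion point to compare the Selmer groups of an elliptic curve and its symmetric square. Varying the local conditions on a fixed self-dual Galois module is the method of \cite{KMR,LHL}, and the random models are those of \cite{Del,PR,BKLPR}.

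For families of twists, Smith \cite{Smi} determined the distribution of full prime-power Selmer groups by a method that uses a growing number of prime factors. Our newforms are not twists of one another, and the number of prime factors is fixed. The depth of the congruence takes the place of his higher descents.

Our results fall short of a complete answer in two ways. For fixed $\ell_0$, they do not decide the ranks at all of the levels left out of Theorem \ref{thm:density}, since Theorem \ref{thm:main} treats only the deepest newform of each level. They also leave open Mazur's question about the rank of $\bT$ at prime level.

\subsection{Running assumptions}
Throughout, $p\ge5$, $\ell_0\equiv1\pmod p$, and $N\in\cN_k$. We assume nothing about the rank of the Hecke algebra of level $\ell_0$. Let $\chi$ be the $p$-adic cyclotomic character. For each prime $q$, fix inertia and decomposition groups $I_q\subset G_q\subset G_\Q$. Fix $\tau_0\in I_{\ell_0}$ generating the maximal pro-$p$ quotient, and $\tau_p\in I_p$ with $\chi(\tau_p)\not\equiv1\pmod p$.

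We also fix an admissible prime $\ell_*\nmid N$ that is not a $p$th power modulo $\ell_0$. It serves only to normalize $M_N$. In statements about density, $\ell_*$ is held fixed and we ignore the levels that it divides, which have density zero.

\section{Galois cohomology and an alternating symbol}\label{sec:symbol}

In this section we define $M_N$ and show that its kernel is the Selmer group of a reducible Galois module that depends only on $\ell_0$.

\subsection{A reducible Galois module}

\begin{lem}\label{lem:c}
There is a cocycle $c:G_\Q\to\Lambda(-1)$, unramified outside $p\ell_0$, with $c|_{G_p}=0$ and $c(\tau_0)=1$. If $R$ is a finite abelian $p$-group and $c':G_\Q\to R(-1)$ is a cocycle that is unramified outside $Np$ and vanishes on $G_p$, then $p^sc'(\tau_0)=0$ and $c'=c\cdot c'(\tau_0)$.
\end{lem}

\begin{proof}
We first show that a class in $H^1(\Q,R(-1))$ that is trivial at $p$ and unramified elsewhere is zero. For $R=\F_p$ this is Herbrand's theorem, because $B_2$ is a $p$-adic unit. The general case follows by induction on $\#R$, using $H^0(\Q_p,\F_p(-1))=0$.

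Now consider the classes in $H^1(\Q,\Lambda(-1))$ that are trivial at $p$ and unramified outside $p\ell_0$. By the Greenberg--Wiles formula \cite[Thm.\ 2.19]{DDT}, there are at least
\[
\#H^1(\Q_{\ell_0},\Lambda(-1))/\#H^0(\Q_{\ell_0},\Lambda(-1))=p^s
\]
of them. Evaluation at $\tau_0$ maps them injectively to $\Lambda$, hence bijectively. This gives $c$.

The relation between Frobenius and tame inertia gives $(\ell_0^2-1)c'(\tau_0)=0$. For admissible $\ell$ we have $H^1(\Q_\ell,R(-1))=0$, since $\ell^2\not\equiv1\pmod p$. Hence $c'-c\cdot c'(\tau_0)$ is unramified everywhere and is a coboundary. It vanishes at $\tau_p$, so it is zero.
\end{proof}

Let $W=\Lambda e_1\oplus\Lambda e_2$, with $G_\Q$ acting by $\left(\begin{smallmatrix}1&\chi c\\0&\chi\end{smallmatrix}\right)$. For a finite $\Lambda$-module $R$ put $W_R=W\otimes R$, so that
\[
0\to R\to W_R\to R(1)\to0
\]
is exact. We call the image of $\kappa\in H^1(\Q,W_R)$ in $H^1(\Q,R(1))=\Q^\times\otimes R$ the \emph{Kummer part} of $\kappa$.

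\subsection{Local conditions}
At $p$ we have $W_R=R\oplus R(1)$. A local class is \emph{flat} if its first component is unramified and its second lies in $\Z_p^\times\otimes R$. By Raynaud \cite{Ray}, $W_R$ has a unique finite flat model over $\Z_p$, and the flat classes form the first flat cohomology group of this model.

At $\ell_0$, put $W_{\ell_0}^+=\Lambda e_1$. At an admissible prime $\ell$, there is a unique $G_\ell$-stable decomposition $W=\Lambda e_1\oplus W_\ell^+$, and the projection to $\Lambda(1)$ is an isomorphism on $W_\ell^+$. Since $\ell\not\equiv1\pmod p$, we obtain an isomorphism
\[
(u_\ell,t_\ell):H^1(\Q_\ell,W_R)=\Hom(G_\ell,R)\oplus(\Q_\ell^\times\otimes R)\xrightarrow{\sim}R\oplus R,
\]
where $u_\ell$ is evaluation at Frobenius and $t_\ell$ is the valuation. A class is unramified if and only if $t_\ell$ vanishes on it. We abbreviate $u_{\ell_*}$ and $t_{\ell_*}$ to $u_*$ and $t_*$.

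\begin{defn}
Let $\Sel_N(W_R)\subset H^1(\Q,W_R)$ consist of the classes that are flat at $p$, are unramified outside $Np$, and come from $H^1(\Q_\ell,W_\ell^+\otimes R)$ at each $\ell\mid N$.
\end{defn}

The condition at $\ell_0$ says that the Kummer part is trivial at $\ell_0$. For $i\ge1$, the condition at $\ell_i$ is the vanishing of $u_{\ell_i}$.

\subsection{The symbol and its reciprocity law}
Let $\lambda:G_\Q\to(\Z/\ell_0\Z)^\times\to\Lambda$ be the character with $\lambda(\ell_*)=1$. The class $\kappa_*=\lambda e_1\in H^1(\Q,W)$ satisfies $u_\ell(\kappa_*)=\lambda(\ell)$ and $t_\ell(\kappa_*)=0$ for all admissible $\ell$.

For admissible $\ell\ne\ell_*$, the class
\[
b_\ell=\ell\cdot\ell_*^{-\lambda(\ell)}\in\Q^\times\otimes\Lambda
\]
is trivial at $\ell_0$. We extend this notation to $\ell=\ell_0$. Since $c(\tau_0)=1$ and $\ell_*$ generates $\Z_{\ell_0}^\times\otimes\Lambda$, the product $c\cup\ell_*$ generates $H^2(\Q_{\ell_0},\Lambda)\cong\Lambda$. We may therefore \emph{define} $\lambda(\ell_0)\in\Lambda$ by requiring that $c\cup b_{\ell_0}$ vanish at $\ell_0$.

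\begin{lem}\label{lem:lift}
Let $\ell$ be $\ell_0$ or an admissible prime other than $\ell_*$. There is a class $\kappa_\ell\in H^1(\Q,W)$ with Kummer part $b_\ell$ that is flat at $p$, is unramified outside $p\ell_0\ell_*\ell$, and satisfies $u_*(\kappa_\ell)=0$.
\end{lem}

\begin{proof}
The obstruction to lifting $b_\ell$ is $c\cup b_\ell\in H^2(\Q,\Lambda)$. It vanishes at $\ell_0$ by construction. It vanishes at $p$ and at admissible primes because $c$ does, and at all other primes because both factors are unramified. By Poitou--Tate duality and the Grunwald--Wang theorem, a locally trivial class in $H^2(\Q,\Lambda)$ is zero. So $b_\ell$ has a lift $\kappa$.

The class $b_\ell$ has a flat local lift at $p$ and an unramified local lift at each $q\nmid p\ell_0\ell_*\ell$. At these primes $\kappa$ differs from the local lift by a $\Lambda$-valued local character, which we may take to be unramified for almost all $q$. As $G_\Q^{\mathrm{ab}}=\prod_q\Z_q^\times$, some global character agrees with all of these on inertia. Subtract it from $\kappa$, and then subtract a multiple of $\kappa_*$ to make $u_*$ vanish.
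\end{proof}

\begin{defn}
For admissible $\ell\ne\ell_*$ and for $\ell'$ as in Lemma \ref{lem:lift}, put $[\ell,\ell']=u_\ell(\kappa_{\ell'})$. Put also $[\ell_0,\ell]=-[\ell,\ell_0]$ and $[\ell_0,\ell_0]=0$. This defines the matrix $M_N$ of \eqref{eq:matrix}, whose rows we index by $*,1,\dots,k$. Let $\wM_N$ be the matrix of size $k+2$ given by the same formula with $0\le i,j\le k$.
\end{defn}

\begin{prop}\label{prop:matrix}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item The matrices $M_N$ and $\wM_N$ are alternating.
\item There is an isomorphism $\Sel_N(W_R)\cong\ker(M_N\mid R^{k+1})$, natural in $R$.
\item The classes in $\Sel_N(W)$ that are trivial at $\ell_0$ inject into $\ker(\wM_N\mid\Lambda^{k+2})$.
\end{enumerate}
\end{prop}

\begin{proof}
The determinant $W\otimes W\to\Lambda(1)$ gives a cup product with values in the Brauer group. At a prime where $W$ splits, it sends $(\phi,b)$ and $(\phi',b')$ to $\phi\cup b'+\phi'\cup b$. In particular it vanishes on two flat classes at $p$. Suppose that $\kappa,\kappa'\in H^1(\Q,W)$ are flat at $p$, that they are otherwise ramified only at $\ell_0$ and at admissible primes, and that $\kappa\cup\kappa'$ vanishes at $\ell_0$. The local invariants sum to zero, so
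\begin{equation}\label{eq:recip}
\sum_{q\text{ admissible}}\big(u_q(\kappa)t_q(\kappa')+t_q(\kappa)u_q(\kappa')\big)=0 .
\end{equation}

(i) For admissible $\ell$ and $\ell'$, both $\kappa_\ell$ and $\kappa_{\ell'}$ come from the isotropic line $\Lambda e_1$ at $\ell_0$. Thus \eqref{eq:recip} applies, and it reads $[\ell,\ell']+[\ell',\ell]=0$. This includes the case $\ell=\ell'$, and $p$ is odd.

(ii) Let $H\subset H^1(\Q,W_R)$ be defined like $\Sel_N(W_R)$, but with no condition at $\ell_*,\ell_1,\dots,\ell_k$. The map $(u_*,t_{\ell_1},\dots,t_{\ell_k}):H\to R^{k+1}$ has the section
\[
x\longmapsto\kappa_x=x_*\kappa_*+\sum_{j=1}^kx_j\kappa_{\ell_j}.
\]
It is also injective. Indeed, the Kummer part of a class in its kernel has the form $\ell_*\otimes r$ and is trivial at $\ell_0$, so $r=0$. The class then comes from a character $G_\Q\to R$ that is unramified outside $\ell_0$. This character is $\lambda r'$ for some $r'\in R$, and applying $u_*$ gives $r'=0$.

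The class $\kappa_x$ lies in $\Sel_N(W_R)$ if and only if the elements
\[
t_*(\kappa_x)=-\sum_j\lambda(\ell_j)x_j,\qquad
u_{\ell_i}(\kappa_x)=\lambda(\ell_i)x_*+\sum_j[\ell_i,\ell_j]x_j\quad(1\le i\le k)
\]
all vanish. They are the coordinates of $M_Nx$.

(iii) If $\kappa_x\in\Sel_N(W)$ is trivial at $\ell_0$, then \eqref{eq:recip} applies to $\kappa_x$ and $\kappa_{\ell_0}$. It gives $\lambda(\ell_0)x_*+\sum_j[\ell_0,\ell_j]x_j=0$. So $x$, extended by $x_0=0$, lies in the kernel of $\wM_N$.
\end{proof}

\begin{rem}
Work modulo $p$, let $L$ be the field cut out by $W$, and let $\ell'$ be an admissible prime that is a $p$th power modulo $\ell_0$. Over the metabelian field $L(\sqrt[p]{\ell'})$, the class $\kappa_{\ell'}$ becomes a character. The primes above $\ell$ split in the corresponding extension exactly when $[\ell,\ell']=0$. If $\ell$ is also a $p$th power modulo $\ell_0$, then $\kappa_\ell\cup\kappa_{\ell'}$ represents, up to sign, the Massey product $\langle\ell,c,\ell'\rangle$. The relation $[\ell,\ell]=0$ is the splitting phenomenon studied in \cite{HPWW}.
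\end{rem}

\section{Galois representations and Eisenstein descent}

In this section we prove Theorem \ref{thm:descent}. We assume that there is an Eisenstein newform of level $N$, so that $\bT$ is a reduced local ring, finite and flat over $\Z_p$. The ring $\bT/I$ is a finite quotient of $\Z_p$.

\subsection{A lattice over the Hecke algebra}
Let $V$ be the free $\bT[1/p]$-module of rank two carrying the Galois representations of the Eisenstein newforms. It has determinant $\chi$, and Frobenius at $q\nmid Np$ has trace $T_q$. We use the following standard facts \cite[Thm.\ 3.1]{DDT}.

Each factor of $V$ is irreducible, and each finite subquotient of a stable lattice is finite flat at $p$. By Fontaine's theorem \cite[Thm.\ 2.6]{Edi}, a residually reducible factor is ordinary at $p$: it has a $G_p$-stable line with unramified quotient. At $\ell\mid N$, each factor is a ramified extension of $\epsilon$ by $\epsilon\chi$, where $\epsilon$ is the unramified character sending Frobenius to $a_\ell(f)=\pm1$. Comparing traces modulo $\fp$ gives $\epsilon=1$, because $\ell\not\equiv-1\pmod p$. This also accounts for the root number $(-1)^k$.

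\begin{prop}\label{prop:lattice}
We have $p^s\in I$, and $V$ has a stable lattice $T=\bT e_1\oplus\bT e_2$ such that:
\begin{enumerate}[label=(\roman*)]
\item $T/IT=W_{\bT/I}$, compatibly with the bases, and $\tau_p$ fixes $e_1$;
\item for each $\ell\mid N$ there is a $\bT$-direct summand $T_\ell^+\cong\bT(1)$ of $T$, stable under $G_\ell$ and lifting $W_\ell^+\otimes\bT/I$, such that $G_\ell$ acts trivially on $T/T_\ell^+$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose a basis $e_1,e_2$ of $V$ on which $\tau_p$ has eigenvalues $1$ and $\chi(\tau_p)$, and write the action as $\rho=\left(\begin{smallmatrix}\alpha&\beta\\ \gamma&\delta\end{smallmatrix}\right)$. Ordinarity gives $\beta|_{G_p}=0$. By the Chebotarev density theorem, $\Tr\rho$ takes values in $\bT$ and is congruent to $1+\chi$ modulo $I$. Evaluating it at $\sigma$ and at $\tau_p\sigma$ shows that $\alpha$ and $\delta$ take values in $\bT$, with $\alpha\equiv1$ and $\delta\equiv\chi$ modulo $I$. Consequently
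\[
\beta(\sigma)\gamma(\sigma')=\alpha(\sigma\sigma')-\alpha(\sigma)\alpha(\sigma')\in I .
\]

Let $B$ be the $\bT$-module generated by the values of $\beta$. It is finitely generated by compactness and faithful by irreducibility. Lemma \ref{lem:c} applies to the cocycle $\chi^{-1}\beta$ with values in $(B/IB)(-1)$. It shows that $B/IB$ is generated by $\beta(\tau_0)$ and is killed by $p^s$. By Nakayama's lemma, $B$ is free on $\beta(\tau_0)$, and so $p^s\in I$. Rescale $e_2$ so that $\beta(\tau_0)=1$. Then $\beta\equiv\chi c$ and $\gamma\equiv0$ modulo $I$, which proves (i).

For admissible $\ell\mid N$, let $T_\ell^+$ be the image of the idempotent $(\rho(\varphi)-1)/(\ell-1)$, where $\varphi\in G_\ell$ lifts Frobenius. For $\ell=\ell_0$, let $T_\ell^+$ be spanned by
\begin{equation}\label{eq:eprime}
e'=(\rho(\tau_0)-1)e_2=e_1+ye_2,\qquad y=\delta(\tau_0)-1\in I .
\end{equation}
In both cases $T_\ell^+$ is a direct summand spanning the $G_\ell$-stable line of $V$. This gives (ii).
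\end{proof}

\subsection{From the Eisenstein ideal to the Selmer group}

\begin{prop}\label{prop:tangent}
Let $R$ be a finite $\bT/I$-module. There is an injection
\[
\Hom_\bT(I,R)\hookrightarrow\Sel_N(W_R),\qquad\theta\mapsto\kappa_\theta .
\]
If $\theta$ is the restriction of a $\Z_p$-linear derivation $\bT\to R$, then $\kappa_\theta$ is trivial at $\ell_0$.
\end{prop}

\begin{proof}
The map $\theta$ induces a Galois-equivariant map $IT=I\otimes_\bT T\to W_R$. Since $e_1$ is invariant modulo $I$, we may define the cocycle $\kappa_\theta(\sigma)=\theta((\rho(\sigma)-1)e_1)$. It is unramified outside $Np$. For $\ell\mid N$ and $\sigma\in G_\ell$ we have $(\rho(\sigma)-1)e_1\in T_\ell^+\cap IT=IT_\ell^+$, which gives the condition at $\ell$.

To check flatness we may assume that $\theta$ is surjective. Then a quotient of the stable lattice $\bT e_1+IT$ is an extension of the trivial module $\bT/I$ by $W_R$, and $\kappa_\theta$ is the boundary of $1$. By \cite{Ray}, this extension prolongs to an exact sequence of finite flat group schemes over $\Z_p$ with constant quotient. Hence $\kappa_\theta$ is flat.

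Suppose that $\kappa_\theta$ is the coboundary of $w\in W_R$. As $\kappa_\theta(\tau_p)=0$, we have $w\in Re_1$, so the cocycle is identically zero. Thus $\theta$ kills all values of $\alpha-1$ and $\gamma$. These generate $I$, because
\[
\Tr\rho-1-\chi=-\det(\rho-1)=\beta\gamma-(\alpha-1)(\delta-1).
\]
So $\theta=0$.

Finally, let $\theta$ be the restriction of a derivation $\partial$, and let $\sigma\in G_{\ell_0}$. Apply $\partial$ to the coordinates of $\rho(\sigma)e'=\chi(\sigma)e'$, with $e'$ as in \eqref{eq:eprime}. Since $\chi(\sigma)\equiv1\pmod{p^s}$, we obtain $\kappa_\theta(\sigma)=(1-\sigma)(\partial(y)e_2)$, which is a coboundary.
\end{proof}

\subsection{The descent}

\begin{proof}[Proof of Theorem \ref{thm:descent}]
The bound $d(f)\le s$ follows from $p^s\in I$. The bound on the number of generators of $I$ follows from Propositions \ref{prop:tangent} and \ref{prop:matrix}(ii) with $R=\F_p$.

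The $\fp$-adic Tate module of $A_f$ is $T_f=T\otimes_\bT\cO$. Put $R=\cO/\fa$, so that $A_f[\fa]\cong W_R$. We claim that the usual $\fa$-Selmer group of $A_f$ is $\Sel_N(W_R)$.

At primes not dividing $Np$, the Kummer condition is the unramified one. At $p$, where $A_f$ has good reduction, it is given by flat cohomology. At $\ell\mid N$, the representation $T_f[1/p]$ has no invariants, so all its local cohomology vanishes by duality and the Euler characteristic formula. Hence $H^1(\Q_\ell,T_f)$ is finite, and the Kummer condition is its image. Let $T_f^+=T_\ell^+\otimes\cO$. The group $H^1(\Q_\ell,T_f/T_f^+)=\Hom(G_\ell,\cO)$ is torsion-free, so $H^1(\Q_\ell,T_f^+)$ surjects onto $H^1(\Q_\ell,T_f)$. By Kummer theory it also surjects onto $H^1(\Q_\ell,T_f^+/\fa)=\Q_\ell^\times\otimes R$. Therefore the Kummer condition is the image of $H^1(\Q_\ell,W_\ell^+\otimes R)$, which proves the claim.

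The group $A_f(\Q)[\fp^\infty]$ is killed by every $a_q(f)-q-1$. So it is the module of invariants of $W_{\cO/I\cO}$, namely $(\cO/I\cO)e_1$. The standard comparison of Selmer groups now gives an exact sequence
\[
0\to R\to\Sel_N(W_R)\to\Sel(f)[\fa]\to0 .
\]
It splits because $R$ is injective as a module over itself. We conclude by Proposition \ref{prop:matrix}(ii).
\end{proof}

\section{Equidistribution of the symbol}

In this section we show that $\wM_N$ is as random as its shape allows. The entry $\lambda(\ell_0)$ does not depend on $N$. The other entries below the diagonal are the coordinates of the vectors
\[
r_j=\big(\lambda(\ell_j),[\ell_j,\ell_0],\dots,[\ell_j,\ell_{j-1}]\big)\in\Lambda^{j+1}\qquad(1\le j\le k).
\]

\begin{thm}\label{thm:equi}
As $N$ runs over $\cN_k$, the tuple $(r_1,\dots,r_k)$ is equidistributed in $\prod_j\Lambda^{j+1}$.
\end{thm}

\subsection{A governing field}
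Fix $\ell_1,\dots,\ell_{j-1}$. Choose a cocycle $\xi:G_\Q\to W^{j+1}$ representing $(\kappa_*,\kappa_{\ell_0},\dots,\kappa_{\ell_{j-1}})$. Let $K$ be the field cut out by $W$, and let $K_j/K$ be the extension cut out by $\xi|_{G_K}$. Then $K_j$ is Galois over $\Q$.

Call $\sigma\in\Gal(K_j/\Q)$ admissible if $\chi(\sigma)\not\equiv\pm1\pmod p$. For such $\sigma$, the quotient $W/(\sigma-1)W$ is free on $e_1$. Let $U(\sigma)\in\Lambda^{j+1}$ be the image of $\xi(\sigma)$ in the $(j+1)$st power of this quotient. Since $e_1$ is invariant, $U$ is a class function. Its value at a Frobenius element for $\ell_j$ is $r_j$.

\begin{lem}\label{lem:image}
On admissible elements, $U$ takes every value equally often.
\end{lem}

\begin{proof}
If $g\in G_K$ and $\xi(g)\in(\Lambda e_1)^{j+1}$, then $U(g\sigma)=\xi(g)+U(\sigma)$. So it suffices to show that the Galois submodule $Y=\xi(G_K)$ contains $(\Lambda e_1)^{j+1}$.

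For $1\le i<j$, a generator of tame inertia at $\ell_i$ lies in $G_K$. Its image under $\xi$ is supported in position $i$, where it generates $W_{\ell_i}^+$. Applying $\tau_0-1$ shows that $Y$ contains the vector with $e_1$ in position $i$ and $0$ elsewhere.

Next, the map $(c,\lambda,b_{\ell_0}):G_{\Q(\mu_{p^s})}\to\Lambda(-1)\oplus\Lambda\oplus\Lambda(1)$ is equivariant, and evaluation at $\tau_0$ shows that each component is surjective. The three twists are distinct modulo $p$, so the map is surjective. Take $g\in G_K$ with $b_{\ell_0}(g)=1$. Then $(\tau_0-1)\xi(g)$ lies in $(\Lambda e_1)^{j+1}$ and has entries $0$ and $e_1$ in positions $*$ and $0$. Finally, take $g'\in G_K$ with $\lambda(g')=1$. Then $(\tau_p-\chi(\tau_p))\xi(g')$ lies in $(\Lambda e_1)^{j+1}$ and has a unit multiple of $e_1$ in position $*$. The vectors we have found generate $(\Lambda e_1)^{j+1}$.
\end{proof}

\subsection{Counting levels}
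We use the Chebotarev theorem of Thorner and Zaman \cite[Thm.\ 1.1]{TZ}. There are absolute constants $c_1,c_2>0$ with the following property. Let $F\neq\Q$ be Galois over $\Q$, of degree $m$ and absolute discriminant $D$, and let $C$ be a conjugacy class. For $x\ge(Dm^m)^{c_1}$, the number of primes up to $x$ with Frobenius in $C$ is
\[
\frac{\#C}{m}\big(\Li(x)-\vartheta\Li(x^{\beta_1})\big)
\Big(1+O\big(e^{-c_2\log x/\log(Dm^m)}+e^{-\sqrt{c_2(\log x)/m}}\big)\Big).
\]
Here $\vartheta\in\{0,\pm1\}$, and $\vartheta=0$ unless $\zeta_F$ has an exceptional zero $\beta_1$, which is real and simple. By \cite[Thm.\ 3]{Sta}, such a zero is a zero of the zeta function of a subfield of degree at most two.

\begin{proof}[Proof of Theorem \ref{thm:equi}]
All constants may depend on $p$, $\ell_0$, $\ell_*$, and $k$. The field $K_j$ has bounded degree and is unramified outside $p\ell_*\ell_0\cdots\ell_{j-1}$, so $\log D\ll\log(2\ell_1\cdots\ell_{j-1})$. It is a $p$-extension of $\Q(\mu_p)$, so its only quadratic subfield is the one in $\Q(\mu_p)$. Thus $\beta_1$ is bounded away from $1$.

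Put $\delta_0=(p-3)/(p-1)$ and $\delta_j=\delta_0p^{-s(j+1)}$. By Lemma \ref{lem:image}, the number of admissible $\ell_j\le x$ with a prescribed value of $r_j$ is
\begin{equation}\label{eq:cheb}
(1+o(1))\,\delta_j\Li(x),\qquad\text{uniformly as }\frac{\log x}{\log(2\ell_1\cdots\ell_{j-1})}\to\infty .
\end{equation}

Prescribe $r_1,\dots,r_k$. We bound from below the number of levels with these values and with $\ell_1\cdots\ell_k\le X$. Let $Z=X^{1/\log\log X}$. Fix a large integer $Q$, and divide $(0,\log\log Z]$ into equal intervals $J_1,\dots,J_Q$. For $j<k$, we restrict to $\log\log\ell_j\in J_{i_j}$, where $i_1\ge2$ and $i_{j+1}\ge i_j+2$. There are $\binom{Q-k+1}{k-1}$ such sequences of indices.

These gaps ensure that \eqref{eq:cheb} applies at each step as $X\to\infty$. Given $\ell_1,\dots,\ell_{k-1}$, the number of choices for $\ell_k$ is
\[
(1+o(1))\frac{\delta_kX}{\ell_1\cdots\ell_{k-1}\log X}.
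\]
For $j<k$, given the earlier primes, partial summation shows that the sum of $1/\ell_j$ over the permitted primes is $(1+o(1))\delta_j(\log\log X)/Q$. Summing in the order $\ell_k,\ell_{k-1},\dots,\ell_1$, and letting $X$ and then $Q$ tend to infinity, we find at least
\[
(1+o(1))\,\delta_1\cdots\delta_k\frac{X(\log\log X)^{k-1}}{(k-1)!\log X}
\]
levels. By Landau's theorem on products of $k$ primes in arithmetic progressions, the total number of levels is asymptotic to the same expression with $\delta_0^k$ in place of $\delta_1\cdots\delta_k$. So each of the finitely many values of $(r_1,\dots,r_k)$ has lower density at least $\prod_jp^{-s(j+1)}$. These lower bounds sum to $1$, and the theorem follows.
\end{proof}

\section{Hecke algebras: central values and deep congruences}

It remains to produce newforms to which Theorem \ref{thm:descent} applies. We use a definite quaternion algebra to find congruences, and then isolate a single newform of large depth.

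\subsection{The mass formula and central values}
Let $k$ be even. Let $X$ be the free $\Z_p$-module on the right ideal classes of a maximal order in the definite quaternion algebra of discriminant $N$. By the theorems of Eichler and Jacquet--Langlands, the degree-zero submodule $X^0$ has one eigenline over $\overline\Q_p$ for each newform of level $N$. The remaining eigenline of $X$ is spanned by $E=\sum_Jw_J^{-1}[J]$, where $2w_J$ is the number of units of the left order of $J$. Each $w_J$ divides $12$, and $T_qE=(q+1)E$. The mass formula gives
\[
\deg E=\frac1{12}\prod_{\ell\mid N}(\ell-1)\in p^s\Z_p^\times .
\]

\begin{lem}\label{lem:mass}
If $k$ is even, there is an Eisenstein newform of level $N$, and $\bT/I=\Lambda$.
\end{lem}

\begin{proof}
For any class $J$, the vector $E-(\deg E)[J]\in X^0$ is primitive. Modulo $p^s$ it is an eigenvector with eigenvalues $q+1$. So the new Hecke algebra maps onto $\Lambda$ with $T_q\mapsto q+1$, necessarily through its Eisenstein local factor $\bT$. On the other hand, $p^s\in I$ by Proposition \ref{prop:lattice}.
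\end{proof}

\begin{prop}\label{prop:L}
Suppose that $k$ is even, $I$ is principal, $N$ is odd, and $\ell_0\equiv1\pmod4$. Then $L(f,1)\ne0$ for every Eisenstein newform $f$ of level $N$.
\end{prop}

\begin{proof}
Let $S$ be a finite set of odd primes other than $p$, none of which is both $1$ modulo $p$ and $3$ modulo $4$. Wiles \cite{Wil} proved that there is an imaginary quadratic field, inert at every prime in $S$, whose class number $h$ is prime to $p$. Apply this to the primes dividing $N$. An orbit of CM points under the class group gives an element of $X$ of degree $h$. Let $x$ be its projection to the Eisenstein summand of $X$, which again has degree $h$. By Waldspurger's theorem \cite{Wal}, $L(f,1)\neq0$ if the $f$-component of $x$ is nonzero.

Some element $\eta=T_q-q-1$ generates $I$. Then $\bT=\Z_p[\eta]$, and by Lemma \ref{lem:mass} the minimal polynomial $g$ of $\eta$ has $v(g(0))=s$. Write $g=g_1g_2$, where $g_1$ is the monic irreducible factor belonging to $f$. Then $v(g_2(0))<s$.

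If the $f$-component of $x$ vanishes, so do its conjugates over $\Q_p$, and $\eta g_2(\eta)x=0$. Hence $g_2(\eta)x\in\Z_pE$. Taking degrees gives $g_2(0)h\in p^s\Z_p$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:density}]
Equidistribution follows from Theorem \ref{thm:equi}. Since $M_N$ is alternating, $\nu(N)\equiv k+1\pmod2$.

Let $k$ be even. By Lemma \ref{lem:mass} and Theorem \ref{thm:descent}, the levels in (i) are exactly those with $\nu(N)=1$, and $I$ is principal at these levels. An alternating form on $\F_p^k$ is non-degenerate with probability $\prod_{i=1}^{k/2}(1-p^{1-2i})$. Summing over the possible kernels in $\F_p^{k+1}$, we find that $\nu(N)=1$ has density
\[
\frac{p^{k+1}-1}{p-1}\,p^{-k}\prod_{i=1}^{k/2}(1-p^{1-2i})=\prod_{i=1}^{k/2}(1-p^{-2i-1}).
\]
This is at least $1-\sum_{i\ge1}5^{-2i-1}=119/120$. The last assertion of (i) is Proposition \ref{prop:L}.

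Let $k$ be odd. By Theorem \ref{thm:descent}, there is no Eisenstein newform if $\nu(N)=0$, and $\Sel(f)[\fp]$ has dimension one if $\nu(N)=2$. The determinant makes $T_f$ symplectically self-dual. So the quotient of $\Sel(f)$ by its divisible part has a non-degenerate alternating pairing compatible with $\cO$ \cite{Fla}, and it cannot be cyclic and nonzero. Hence $\Sel(f)\cong\cO\otimes\Q_p/\Z_p$ when $\nu(N)=2$.

Finally, $\F_p^{k+1}$ has fewer than $2p^{4(k-3)}$ subspaces of dimension four, and each lies in the kernel with probability $p^{6-4k}$. So $\nu(N)\ge4$ has density less than $2p^{-6}$.
\end{proof}

\subsection{Isolating a deep newform}
A priori, the congruence modulo $p^s$ in Lemma \ref{lem:mass} could be shared among many newforms of small depth. The following form of Hensel's lemma rules this out when there are few derivations. It needs no complete intersection hypothesis.

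\begin{lem}\label{lem:hensel}
Suppose that $\bT/I=\Lambda$ and that $\#\Der_{\Z_p}(\bT,\Lambda)=p^h$ with $2h<s$. Then exactly one newform of level $N$ has depth greater than $h$. It has $\cO=\Z_p$ and depth at least $s-h$.
\end{lem}

\begin{proof}
Write $\bT=\Z_p[x_1,\dots,x_m]/\mathcal J$, where the $x_i$ map to generators of $I$. Every $g\in\mathcal J$ has $g(0)\in p^s\Z_p$. The Eisenstein newforms correspond to the zeros $z\in\overline\Z_p^{\,m}$ of $\mathcal J$, and the depth is $v(z)=\min_iv(z_i)$.

The gradients at $0$ of the elements of $\mathcal J$ form a submodule of $\Z_p^m$, whose annihilator in $\Lambda^m$ is $\Der_{\Z_p}(\bT,\Lambda)$. As $h<s$, this submodule has index $p^h$. Choose $g_1,\dots,g_m\in\mathcal J$ whose gradients form a basis of it. Their Jacobian determinant at $0$ has valuation $h$. By Hensel's lemma, they have exactly one common zero $z\in\overline\Z_p^{\,m}$ with $v(z)>h$, and $z\in p^{s-h}\Z_p^m$. It remains to show that $z$ is a zero of all of $\mathcal J$.

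Write $g_i=\sum_ja_{ij}\cdot(x_j-z_j)$ with $a_{ij}\in\Z_p[x_1,\dots,x_m]$, and let $\Delta=\det(a_{ij})$. Then $\Delta(z)$ is the Jacobian determinant at $z$. Since $v(z)>h$, both $\Delta(z)$ and $\Delta(0)$ have valuation $h$. So $\Delta$ is nonzero in $\bT/I$, and hence in $\bT$. Because $\bT$ is reduced and flat, $\Delta(z')\neq0$ for some zero $z'$ of $\mathcal J$. The equations $\sum_ja_{ij}(z')(z_j'-z_j)=0$ then force $z'=z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The matrix $\wM_N$ has even size $2n$. Let $t=t(N)$ be the valuation of its Pfaffian, with the convention that $0\in\Lambda$ has valuation $s$. Define $\cN_k'$ by the condition $t<s/4$.

We first bound the density of the complement. Let $P$ be a polynomial over $\Lambda$ in $x_1,\dots,x_n$, of degree at most one in each variable, in which $x_1\cdots x_n$ has unit coefficient. For real $0<r\le s/n$ and uniformly random $x_i$, we claim that
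\begin{equation}\label{eq:anti}
\Pr[v(P)\ge nr]\le np^{-r}.
\end{equation}
Write $P=x_nP_1+P_2$, with $P_1$ and $P_2$ independent of $x_n$. Whenever $v(P_1)\le(n-1)r$, the event has probability at most $p^{-r}$ in the variable $x_n$. So \eqref{eq:anti} follows by induction on $n$.

Since $k\ge2$, there is a perfect matching of the indices $*,0,\dots,k$ that does not pair $*$ with $0$. Fix all entries of $\wM_N$ outside this matching. The Pfaffian is then a polynomial of the above kind in the remaining $n$ entries, which are uniformly distributed by Theorem \ref{thm:equi}. Taking $r=s/(4n)$ shows that $\cN_k'$ has density at least $1-\varepsilon$.

Now let $N\in\cN_k'$. The elementary divisors of an alternating matrix occur in pairs, so the kernel of $\wM_N$ has order $p^{2t}$. A derivation of $\bT=\Z_p+I$ is determined by its restriction to $I$. Lemma \ref{lem:mass} and Propositions \ref{prop:tangent} and \ref{prop:matrix}(iii) therefore give
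\[
\#\Der_{\Z_p}(\bT,\Lambda)\le p^{2t}<p^{s/2}.
\]
By Lemma \ref{lem:hensel}, exactly one newform $f_N$ has depth $d>s/2$, and it has $\cO=\Z_p$.

Choose any alternating lift of $M_N$ to $\Z_p$, and let $G_N$ be the torsion subgroup of its cokernel. Expanding $\Pf(\wM_N)$ along row $0$ shows that some principal submatrix of $M_N$ of size $k$ has Pfaffian of valuation at most $t$. So the lift has rank $k$, and $G_N$ is killed by $p^t$ and does not depend on the lift. As $d>t$, Theorem \ref{thm:descent} gives
\[
\Z/p^d\Z\oplus\Sel(f_N)[p^d]\cong\Z/p^d\Z\oplus G_N .
\]
Thus $\Sel(f_N)[p^d]\cong G_N$. This group has no element of order $p^d$, so it is all of $\Sel(f_N)$. Therefore $A_{f_N}(\Q)$ is finite and $\Sha(f_N)\cong G_N$, which proves (i).

By Theorem \ref{thm:equi}, $M_N$ is distributed as the reduction of a Haar-random alternating matrix over $\Z_p$. The density in (ii) is therefore the probability that the torsion subgroup of its cokernel is $G$ and that $t<s/4$. This lies between $P_k(G)-\varepsilon$ and $P_k(G)$.
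\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:all}]
Take $k=2r$. The alternating matrices of size $k+1$ with cokernel $\Z_p\oplus H\oplus H$ form a non-empty open set, so $P_k(H\times H)>0$. By Dirichlet's theorem we may choose $\ell_0$ with $s$ so large that $\varepsilon<P_k(H\times H)$. Now apply Theorem \ref{thm:main}.
\end{proof}

\begin{thebibliography}{BKLPR15}

\bibitem[BKLPR15]{BKLPR}
M.~Bhargava, D.~Kane, H.~Lenstra, B.~Poonen, and E.~Rains.
Modeling the distribution of ranks, Selmer groups, and Shafarevich--Tate groups of elliptic curves.
\emph{Camb. J. Math.} 3 (2015), 275--321.

\bibitem[CE05]{CE}
F.~Calegari and M.~Emerton.
On the ramification of Hecke algebras at Eisenstein primes.
\emph{Invent. Math.} 160 (2005), 97--144.

\bibitem[DDT97]{DDT}
H.~Darmon, F.~Diamond, and R.~Taylor.
Fermat's last theorem.
In \emph{Elliptic curves, modular forms \& Fermat's last theorem}, 2nd ed., Int. Press, 1997, 2--140.

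\bibitem[Del01]{Del}
C.~Delaunay.
Heuristics on Tate--Shafarevitch groups of elliptic curves defined over $\Q$.
\emph{Experiment. Math.} 10 (2001), 191--196.

\bibitem[Dum02]{Dum}
N.~Dummigan.
Symmetric squares of elliptic curves: rational points and Selmer groups.
\emph{Experiment. Math.} 11 (2002), 457--464.

\bibitem[Edi92]{Edi}
B.~Edixhoven.
The weight in Serre's conjectures on modular forms.
\emph{Invent. Math.} 109 (1992), 563--594.

\bibitem[Fis03]{Fis}
T.~Fisher.
The Cassels--Tate pairing and the Platonic solids.
\emph{J. Number Theory} 98 (2003), 105--155.

\bibitem[Fla90]{Fla}
M.~Flach.
A generalisation of the Cassels--Tate pairing.
\emph{J. Reine Angew. Math.} 412 (1990), 113--127.

\bibitem[HPWW26]{HPWW}
C.~Hsu, A.~Pozzi, P.~Wake, and C.~Wang-Erickson.
Eisenstein congruences in tame families and the class group of a metabelian extension.
arXiv preprint, October 2026.

\bibitem[HWWE25]{HWWE}
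C.~Hsu, P.~Wake, and C.~Wang-Erickson.
Explicit non-Gorenstein $R=\bT$ via rank bounds I: Deformation theory.
\emph{Selecta Math.} 31 (2025), Paper No.~18.

\bibitem[KMR14]{KMR}
Z.~Klagsbrun, B.~Mazur, and K.~Rubin.
A Markov model for Selmer ranks in families of twists.
\emph{Compos. Math.} 150 (2014), 1077--1106.

\bibitem[LHL16]{LHL}
B.~V. Le~Hung and C.~Li.
Level raising mod 2 and arbitrary 2-Selmer ranks.
\emph{Compos. Math.} 152 (2016), 1576--1608.

\bibitem[Mar17]{Mar}
K.~Martin.
The Jacquet--Langlands correspondence, Eisenstein congruences, and integral $L$-values in weight 2.
\emph{Math. Res. Lett.} 24 (2017), 1775--1795.

\bibitem[Maz77]{Maz}
B.~Mazur.
Modular curves and the Eisenstein ideal.
\emph{Publ. Math. IH\'ES} 47 (1977), 33--186.

\bibitem[PR12]{PR}
B.~Poonen and E.~Rains.
Random maximal isotropic subspaces and Selmer groups.
\emph{J. Amer. Math. Soc.} 25 (2012), 245--269.

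\bibitem[Ray74]{Ray}
M.~Raynaud.
Sch\'emas en groupes de type $(p,\dots,p)$.
\emph{Bull. Soc. Math. France} 102 (1974), 241--280.

\bibitem[Rib76]{Rib}
K.~Ribet.
A modular construction of unramified $p$-extensions of $\Q(\mu_p)$.
\emph{Invent. Math.} 34 (1976), 151--162.

\bibitem[Smi22]{Smi}
A.~Smith.
The distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families I.
arXiv:2207.05674.

\bibitem[Sta74]{Sta}
H.~Stark.
Some effective cases of the Brauer--Siegel theorem.
\emph{Invent. Math.} 23 (1974), 135--152.

\bibitem[TZ19]{TZ}
J.~Thorner and A.~Zaman.
A unified and improved Chebotarev density theorem.
\emph{Algebra Number Theory} 13 (2019), 1039--1068.

\bibitem[Wal85]{Wal}
J.-L. Waldspurger.
Sur les valeurs de certaines fonctions $L$ automorphes en leur centre de sym\'etrie.
\emph{Compos. Math.} 54 (1985), 173--242.

\bibitem[Wil15]{Wil}
A.~Wiles.
On class groups of imaginary quadratic fields.
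\emph{J. Lond. Math. Soc.} 92 (2015), 411--426.

\bibitem[WWE20]{WWE1}
P.~Wake and C.~Wang-Erickson.
The rank of Mazur's Eisenstein ideal.
\emph{Duke Math. J.} 169 (2020), 31--115.

\bibitem[WWE21]{WWE2}
P.~Wake and C.~Wang-Erickson.
The Eisenstein ideal with squarefree level.
\emph{Adv. Math.} 380 (2021), Paper No.~107543.

\bibitem[Yoo19]{Yoo}
H.~Yoo.
Non-optimal levels of a reducible mod $\ell$ modular representation.
\emph{Trans. Amer. Math. Soc.} 371 (2019), 3805--3830.

\end{thebibliography}

\end{document}
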